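\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{lemma}[The]{Lemma}
\newtheorem{proposition}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rks}[The]{Remarks}

\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\lambda_\perp}

\title{Law of large numbers for random walks on driven lattice gases}
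\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an elliptic random walk whose steps depend locally on a conservative particle system in equilibrium. In dimension one, we prove the strong law of large numbers on every locally irreducible, finite-range lattice gas with one conservation law and a product invariant measure. No density is excluded. The gas need not be attractive or reversible, and the walk need not be monotone, nearest-neighbour or ballistic. The speed is moreover continuous at the critical densities, where it equals the characteristic speed of the gas.

In high dimension, we prove the strong law on the asymmetric exclusion process with drift along an axis, and on more general gases, by constructing an invariant density of finite entropy for the environment seen from the walk.

Monotone couplings do not exist in this generality. We follow instead the information that the walk has collected about its environment, through weighted inequalities for conditional entropies.
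\end{abstract}

\section{Introduction}

A random walk in a dynamic random environment models a tracer carried by a medium that evolves on its own. If the medium forgets its state quickly, the tracer behaves much like a homogeneous walk. A fluid does not forget quickly. Its particles are conserved, its density fluctuations last for a long time, and a walk that travels with them keeps meeting what it has already seen. The existence of a speed is then a real question, which space-time ergodicity alone does not settle~\cite{BHT}.

The known answers rely on the fine structure of a few models. For symmetric exclusion and for independent symmetric particles on $\dZ$, the law of large numbers holds at all densities but at most one~\cite{HKT,CKKR}. Conchon-Kerjan and Palaniappan~\cite{CKP} recently allowed the environment to drift. They obtain the law of large numbers outside a countable set of densities for an axiomatic class of environments, and outside a single density for independent particles with a common drift. They leave open the case of the asymmetric simple exclusion process (ASEP), as well as the existence and continuity of the speed at the critical density, where the walk moves with the environment.

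All these works compare two environments of nearby densities. They therefore need an \emph{attractive} dynamics, that is, one which preserves the order of configurations, and a nearest-neighbour walk which responds monotonically to it. Most driven lattice gases are not attractive. In dimension two and above the paths of the walk are not ordered either, and the only non-perturbative result that we know of concerns independent particles~\cite{BV}.

In this paper we do without any comparison of environments. On $\dZ$, we obtain the law of large numbers at every density for a general class of gases with a product equilibrium, attractive or not. The same point of view gives a law of large numbers on interacting, non-reversible gases in high dimension.

\subsection{Model}\label{sec:model}

\textbf{The environment.}
Fix a finite alphabet $S$, a range $R\geq1$, and rates $\lambda(\sigma,\sigma')\geq0$ for words $\sigma,\sigma'\in S^{R+1}$. The environment $(\eta_t)_{t\geq0}$ is the Markov process on $S^{\dZ}$ with generator
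\begin{equation}\label{eq:gen}
Lf(\eta)=\sum_{z\in\dZ}\ \sum_{\sigma\in S^{R+1}}\lambda(\eta|_{[z,z+R]},\sigma)\,\big(f(\eta^{z,\sigma})-f(\eta)\big),
\end{equation}
where the \emph{move} $\eta\mapsto\eta^{z,\sigma}$ writes $\sigma$ on $[z,z+R]$. We use two assumptions.
\begin{enumerate}[label=(P.\arabic*)]
\item\label{P1} \emph{(Product equilibrium.)} The measure $\mu=\pi^{\otimes\dZ}$ is invariant, and $\pi_*:=\min_{S}\pi>0$.
\item\label{P2} \emph{(Local irreducibility.)} There is $R'$ such that, in every configuration, the letters at $0$ and $1$ can be exchanged by a sequence of moves of positive rate inside $[-R',R']$, each performed forwards or backwards.
\end{enumerate}
A function $b:S\to\dR$ is \emph{conserved} if $\sum_ib(\sigma_i)=\sum_ib(\sigma'_i)$ whenever $\lambda(\sigma,\sigma')>0$. Let $\cC$ be the space of conserved functions with $\pi[b]=0$. Its dimension is the \emph{number of conservation laws}. For $b\in\cC$, the current of $b$ across the bond $\{-1,0\}$ is the local function $j_b=L\sum_{x\geq0}b(\eta(x))$. Let $\gamma_-$ and $\gamma_+$ be the minimum and the maximum of
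\begin{equation}\label{eq:gamma}
\frac1{\pi[b^2]}\sum_{x\in\dZ}\mu\big[j_b\,b(\eta(x))\big],\qquad b\in\cC\setminus\{0\},
\end{equation}
with $\gamma_\pm=0$ if $\cC=\{0\}$. If $\dim\cC\leq1$, we call $\gamma:=\gamma_-=\gamma_+$ the \emph{characteristic speed}. For an exclusion-type gas, $\gamma$ is the derivative of the mean current with respect to the density.

\medskip\noindent
\textbf{The random walk.}
Let $\cZ\subseteq[-R,R]$ be an arithmetic progression of at least two integers. Let $p(\eta,\cdot)$ be a probability on $\cZ$ that depends only on $\eta|_{[-R,R]}$ and is \emph{elliptic}: $p(\eta,z)\geq\kappa>0$ for all $\eta$ and all $z\in\cZ$. Given the environment, $X$ is the Markov chain with $X_0=0$ and
\begin{equation}\label{eq:walk}
P^\eta(X_{n+1}=x+z\mid X_n=x)=p(\tau_x\eta_n,z),\qquad \tau_x\eta:=\eta(x+\cdot).
\end{equation}
We write $\dP^\nu$ for the joint law of $(\eta,X)$ when $\eta_0\sim\nu$, and $\dP=\dP^\mu$. The elliptic walk of~\cite{HKT,CKKR,CKP} corresponds to $\cZ=\{-1,1\}$, with $p(\eta,1)$ a function of $\eta(0)$.

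\subsection{Results}

Our first result concerns dimension one.

\begin{The}\label{thm:one}
Assume \ref{P1} and \ref{P2}, with at most one conservation law. Then there is a constant $v=v(\pi)$ such that
\[
\frac{X_n}{n}\underset{n\to\infty}{\longrightarrow}v\qquad\dP\text{-a.s.}
\]
Moreover, if $v(\pi)=\gamma$, then $v(\pi_k)\to v(\pi)$ for every sequence $\pi_k\to\pi$ of marginals satisfying \ref{P1}.
\end{The}

\begin{Rks}
\emph{Examples.} The theorem applies to every finite-range exclusion process whose jumps generate $\dZ$, at every density $\rho\in(0,1)$, and so answers the question on ASEP in~\cite{CKP}. It applies to multi-lane exclusion with symmetric lane changes. A non-attractive example is the Katz--Lebowitz--Spohn gas~\cite{KLS} in which a particle at $x$ jumps to an empty site $x+1$ at rate $1+a\,(1-\eta(x-1)-\eta(x+2))$, with $0<|a|<1$.

\emph{Several conservation laws.} For any value of $\dim\cC$, the proof gives the following alternative. Either $X_n/n$ converges a.s.\ to a constant outside $[\gamma_-,\gamma_+]$, or a.s.\ all its limit points lie in $[\gamma_-,\gamma_+]$.
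\end{Rks}

For our second result, write $\dZ^d=\dZ\times\dZ^{d-1}$. Each line $\dZ\times\{a\}$ evolves by the generator $L$. In addition, the letters at $(x,a)$ and $(x,a')$ are exchanged at rate $\lp>0$ whenever $a$ and $a'$ are neighbours. Under \ref{P1}, the measure $\mu=\pi^{\otimes\dZ^d}$ is invariant, and we start the environment from it. The walk is defined by~\eqref{eq:walk}, where $\cZ$ is now any subset of $[-R,R]^d$ with at least two points, and $p$ is elliptic and depends on the letters in $[-R,R]^d$.

\begin{The}\label{thm:high}
Assume \ref{P1} and $d\geq22+8\log(1/\pi_*)$. Then the Markov chain $(\tau_{X_n}\eta_n)_{n\geq0}$ has an ergodic invariant probability $\bar\mu$ that is equivalent to $\mu$ and has finite relative entropy with respect to $\mu$. Moreover,
\[
\frac{X_n}{n}\underset{n\to\infty}{\longrightarrow}\sum_{z\in\cZ}z\,\bar\mu[p(\cdot,z)]\qquad\dP\text{-a.s.}
\]
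\end{The}

The threshold depends neither on the rates nor on the walk, and the number of conservation laws is arbitrary. For instance, the theorem covers ASEP on $\dZ^d$ with drift along an axis, at density $1/2$, for every $d\geq28$.

\subsection{Proof structure}

\textbf{Proof of Theorem~\ref{thm:one}.}
We condition the environment on the past of the walk, and measure what the walk knows about site $x$ by a conditional entropy $h_x$. The main estimate, Proposition~\ref{prop:transport}, says that this information is carried at the characteristic speed, up to errors located where the density is atypical. A step of the walk creates information only next to the walk. Hence, if the walk outruns the characteristic, the environment ahead of it is in equilibrium even given its past (Proposition~\ref{prop:fresh}).

Suppose now that $X_n/n$ does not converge to $\gamma$. Up to a reflection, the walk then has long fast stretches. From these we extract a stationary sequence of steps and a candidate speed $v>\gamma$. We extrapolate the trajectory linearly, and start a second walk in the fresh environment next to the predicted position. If the second walk is slower or faster than $v$ over $m$ steps, it forces the first one to bend at scale $m$. For any stationary sequence, the probabilities of bending are summable along geometric scales. So the deviation probabilities of $X_m/m$ are summable too, which gives the strong law.

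\medskip\noindent
\textbf{Proof of Theorem~\ref{thm:high}.}
Here we show that the total information stays bounded. We weight each line by a quantity that grows with its space-time distance to the past trajectory, and order the lines by their weights. For conditional entropies taken in this order, the dynamics inside the lines can only help, and the exchanges satisfy a Hardy-type inequality (Lemma~\ref{lem:hardy}). In high dimension, the weighted entropy then decreases at a rate proportional to the total information, while each step increases it by a bounded amount.

\subsection{Related works and discussion}

\textbf{Earlier laws of large numbers.}
Regeneration arguments were developed for symmetric exclusion~\cite{HS} and for independent particles~\cite{HHSST,BHSST}, first in perturbative regimes. Environments with polynomial mixing in time are treated in~\cite{BHT}, and in~\cite{Allasia} for walks of finite range. The closest results to Theorem~\ref{thm:one} are those of~\cite{CKP}, described above, and of~\cite{ABHS}. The latter covers ASEP and the zero-range process when the walk is assumed to be ballistic and faster than a bound on the propagation of dependence. The closest result to Theorem~\ref{thm:high} is that of Bethuelsen and V\"ollering~\cite{BV}, for independent particles in $d\geq5$.

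\medskip\noindent
\textbf{Borrowed ideas.}
Balancing the dissipation of entropy in a region against its flux through the boundary goes back to Holley and Stroock~\cite{HolleyStroock} and Fritz~\cite{Fritz}. Deducing local equilibrium from small dissipation is the method of~\cite{GPV,Yau}, and relative entropy in a moving frame is classical for conservation laws~\cite{Dafermos}. That fluctuations of ASEP follow characteristics was shown in~\cite{FF}. Our second walk plays the role of the traps and threatened points of~\cite{BHT,HKT}. Stationary limits of the steps appear in~\cite{Varadhan}, and Lemma~\ref{lem:bend} is a standard square function bound, see~\cite{JKRW}. The weight in Section~\ref{sec:high} follows the usual derivation of Hardy inequalities from positive supersolutions, and the last step there is Kozlov's argument~\cite{Kozlov}.

\medskip\noindent
\textbf{What we do not prove.}
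Our alphabet is finite, so the Poisson clouds of~\cite{CKP} are not covered. We obtain neither the continuity of $v$ when $v\neq\gamma$, nor the order of the fluctuations. We expect the law of large numbers for ASEP in every dimension and for every direction of the drift. Theorem~\ref{thm:high} falls short of this, and its threshold is certainly not optimal.

\subsection{Plan of the paper}
Section~\ref{sec:basic} collects basic properties and states the transport inequality, whose proof is in Appendix~\ref{app}. Section~\ref{sec:fresh} studies the environment ahead of the walk. Theorem~\ref{thm:one} is proved in Section~\ref{sec:speed}. Theorem~\ref{thm:high} is proved in Section~\ref{sec:high}, which does not use the transport inequality.

\subsection{Notation}
We write $\nu[f]$ for $\int f\,d\nu$ and $\nu e^{tL}$ for the law of $\eta_t$ when $\eta_0\sim\nu$. For $b:S\to\dR$ we set $\|b\|^2=\pi[b^2]$. Intervals of sites are intervals of integers. Relative entropy is denoted by $H(\cdot\,|\,\cdot)$, total variation distance by $\mathrm{TV}$, and $\Hel^2(q,q')=\sum(\sqrt q-\sqrt{q'})^2$. Recall that, for every event $A$,
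\begin{equation}\label{eq:hel}
\mathrm{TV}\leq\Hel,\qquad \Hel^2\leq\min(2\,\mathrm{TV},H),\qquad q(A)\leq2q'(A)+2\Hel^2(q,q').
\end{equation}
Positive constants $c,C$ may change from line to line. They may depend on the model and on the parameters fixed in the current section, but never on a law $\nu$, a time or a scale.

\section{Basic properties of the environment and of the walk}\label{sec:basic}

\subsection{Finite propagation and finite boxes}\label{sec:boxes}
We build all copies of the environment from the same marked Poisson clocks, one for each window $[z,z+R]$; see~\cite{Liggett}. A disagreement between two copies advances by at most $R$ sites when a nearby clock rings. Hence there is $V\geq\max(R,|\gamma_-|,|\gamma_+|)$ such that, for $s\geq1$ and $-\infty\leq a<b\leq\infty$,
\begin{equation}\label{eq:cone}
\parbox{0.8\textwidth}{two copies that agree on $[a,b]$ at time $0$ agree on $[a+Vs,b-Vs]$ throughout $[0,s]$, with probability at least $1-2e^{-s}$.}
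\end{equation}

The \emph{dynamics in a finite box} is the Markov chain obtained by redrawing the letters outside the box from $\pi$ at each ring. We identify a law on the box with its extension by independent $\pi$-distributed letters. If $\nu_t$ is the law of this chain, then $\frac d{dt}\nu_t[f]=\nu_t[Lf]$ for every function $f$ of the box. The chain preserves $\mu$, and positive densities stay positive. By finite propagation, it converges in law to the infinite system as the box grows. The same holds for the system of Theorem~\ref{thm:high}.

\subsection{Conditional entropies and their transport}
Let $\cF_{<x}$ be generated by the letters to the left of $x$. For a law $\nu$ on $S^\dZ$, set
\[
h_x(\nu)=\nu\Big[H\big(\nu(\eta(x)\in\cdot\mid\cF_{<x})\,\big|\,\pi\big)\Big]\ \in\ [0,\log(1/\pi_*)].
\]
By convexity, conditioning on fewer letters decreases this quantity, and $h_x$ is the increasing limit of its versions with finitely many letters. So $h_x$ is lower semicontinuous in $\nu$, and by the chain rule every interval $J$ satisfies
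\begin{equation}\label{eq:chain}
H(\nu|_J\,|\,\mu|_J)\leq\sum_{x\in J}h_x(\nu)\leq H(\nu\,|\,\mu).
\end{equation}

Given $\eps_0>0$, a block $[x,x+\ell)$ is \emph{irregular} if the empirical law $\hat\pi$ of its letters satisfies $\|\hat\pi/\pi-1\|>\eps_0$. Under $\mu$ this has probability at most $Ce^{-c\ell}$. Given $\theta\in(0,1)$, let
\[
\phi(x)=\frac1{1+e^{-\theta x}},\qquad w=\phi',\qquad \ell=\lceil\theta^{-1/5}\rceil .
\]
Note that $w\leq\theta\phi$, and that $\log w$ and $\log\phi$ are $\theta$-Lipschitz. For $y\in\dR$, define
\begin{gather*}
\Phi_y(\nu)=\sum_x\phi(x-y)h_x(\nu),\qquad \Psi_y(\nu)=\sum_xw(x-y)h_x(\nu),\\
I_y(\nu)=\sum_xw(x-y)\,\nu\big([x,x+\ell)\text{ is irregular}\big).
\end{gather*}
Thus $\Phi_y$ measures the information to the right of $y$, and $\Psi_y$ its density near $y$.

\begin{proposition}[Transport inequality]\label{prop:transport}
Assume \ref{P1} and \ref{P2}, and let $u_0>\gamma_+$. There are $\eps_0,\theta_0,c_1,C_1>0$ such that, for all $\theta\leq\theta_0$, $u\geq u_0$, $y\in\dR$, $t\geq0$ and every law $\nu$,
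\[
\Phi_{y+ut}(\nu e^{tL})+c_1\int_0^t\Psi_{y+us}(\nu e^{sL})\,ds\ \leq\ \Phi_y(\nu)+C_1\int_0^tI_{y+us}(\nu e^{sL})\,ds .
\]
The constants depend on $\pi$ and $u_0$ only through lower bounds on $\pi_*$ and on $u_0-\gamma_+$.
\end{proposition}

\subsection{An elementary substitute for monotonicity}
Two of our walks may cross, but ellipticity limits the effect of this. Let $\mathsf g$ be the common difference of $\cZ$, and write $P^\eta_{x,n}$ for the law of the walk started from $x$ at time $n$.

\begin{lemma}\label{lem:mono}
Let $x\leq z$ with $z-x\in\mathsf g\dZ$. For every environment, all integers $n,m\geq0$ and all $y\in\dR$,
\[
P^\eta_{x,n}(X_{n+m}\leq y)\geq\kappa\,P^\eta_{z,n}(X_{n+m}\leq y),\qquad
P^\eta_{z,n}(X_{n+m}\geq y)\geq\kappa\,P^\eta_{x,n}(X_{n+m}\geq y).
\]
\end{lemma}

\begin{proof}
By symmetry we only prove the first inequality, with $n=0$ and $x<z$. Put $f_k(\cdot)=P^\eta_{\cdot,k}(X_m\leq y)$. Let $X$ and $Z$ be independent walks from $x$ and $z$. Let $\tau$ be the first $k<m$ such that $Z_{k+1}-X_k\leq\max\cZ$, or $\tau=m$ if there is none. By induction, $X_k<Z_k$ for $k\leq\tau$.

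If $\tau<m$, then $Z_{\tau+1}-X_\tau$ lies between $\min\cZ$ and $\max\cZ$, in the right class modulo $\mathsf g$. So it belongs to $\cZ$, and $f_\tau(X_\tau)\geq\kappa f_{\tau+1}(Z_{\tau+1})$. If $\tau=m$, then $f_m(X_m)\geq f_m(Z_m)$. Both $f_k(X_k)$ and $f_{(k+1)\wedge m}(Z_{(k+1)\wedge m})$ are martingales for the filtration $\sigma(X_0,\dots,X_k,Z_0,\dots,Z_{k+1})$, and $\tau$ is a stopping time for it. Optional stopping gives $f_0(x)\geq\kappa f_0(z)$.
\end{proof}

\section{The environment ahead of the walk}\label{sec:fresh}

In this section and the next, we assume \ref{P1} and \ref{P2}. Fix $u\in(\gamma_+,R)$ and $\beta>0$ such that $u_0:=u-4\beta>\gamma_+$.

An \emph{admissible sequence} is a family $(\pi_T,\nu^T)$, indexed by an infinite set of integers $T$, such that $\pi_T\to\pi$, each $\pi_T$ satisfies \ref{P1}, and the law $\nu^T$ satisfies
\begin{equation}\label{eq:adm}
\nu^T\leq T^{10}\mu_T,\qquad\text{where }\mu_T=\pi_T^{\otimes\dZ}.
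\end{equation}
We fix such a sequence and work under $\dP^{\nu^T}$. Entropies and irregular blocks refer to $\pi_T$. Since $\gamma_+$ is continuous in $\pi$, Proposition~\ref{prop:transport} holds with the same constants for all large $T$.

Let $\cX_n=\sigma(X_0,\dots,X_n)$. For $t\geq0$, let $\nu_t$ be the law of $\eta_t$ given $\cX_{\lceil t\rceil}$. The steps in $\cX_{\lceil t\rceil}$ use the environment only before time $t$, so the law of $\eta_{t+s}$ given $\cX_{\lceil t\rceil}$ is $\nu_te^{sL}$. Define the \emph{front}
\[
F_t=ut+\max_{0\leq k\leq\lceil t\rceil}(X_k-uk).
\]
It is $\cX_{\lceil t\rceil}$-measurable, it satisfies $F_n\geq X_n$, and for $t\leq t'$,
\begin{equation}\label{eq:front}
u(t'-t)\leq F_{t'}-F_t\leq V(t'-t)+2V.
\end{equation}
We study the environment at time $t+s$ in the window $J_{t,s}=[F_t+(u-\beta)s,\ F_t+2Vs]$, through
\[
\Delta_T(s)=\frac1T\int_0^T\dE^{\nu^T}\Big[\Hel^2\big(\nu_te^{sL}|_{J_{t,s}},\ \mu_T|_{J_{t,s}}\big)\Big]\,dt .
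\]

\begin{proposition}\label{prop:fresh}
For all $s$ large enough, $\limsup_{T}\Delta_T(s)\leq e^{-cs^{1/10}}$.
\end{proposition}

\begin{proof}
We write $\dE$ for $\dE^{\nu^T}$. At scale $s$ we use $\theta=s^{-1/2}$, so that blocks have length $\ell_s=\lceil s^{1/10}\rceil$. Let $B_{t,s}$ be the event that, at time $t$, some irregular block of length $\ell_s$ starts within distance $20Vs$ of $F_t$. Set
\[
\iota_T(s)=\frac1T\int_0^T\dP^{\nu^T}(B_{t,s})\,dt,\qquad \zeta_T(s)=\iota_T(s)+e^{-c\sqrt s}+\frac{\log T}T .
\]
We first show that $\Delta_T(s)\leq Cs^2\zeta_T(s)$, and then bound $\iota_T(s)$ by means of $\Delta_T(s^2)$.

\smallskip\noindent
\textbf{Step 1: the information just ahead of the front.}
Fix $a\in[\beta s,10Vs]$ and follow $\Phi_{F_t+a}(\nu_t)$ in time. At time $0$ it is at most $10\log T$, by~\eqref{eq:chain} and~\eqref{eq:adm}. On each interval $(n,n+1]$ the front moves at speed $u$ and $\nu_t$ evolves by $L$, so Proposition~\ref{prop:transport} applies.

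Two things happen just after an integer time $n$. The front may jump to the right, which decreases $\Phi$. Also, we condition on $X_{n+1}$. By Bayes' formula, this multiplies $\nu_n$ by a function of the letters in $(-\infty,F_n+R]$. For $x>F_n+R$, the conditional law of $\eta(x)$ given $\cF_{<x}$ is therefore unchanged, and $h_x$ is unchanged on average over the step. The remaining sites have total weight
\[
\sum_{x\leq F_n+R}\phi(x-F_n-a)\leq Ce^{-c\sqrt s}.
\]
Finally, $\dE[I_{F_t+a}(\nu_t)]\leq C\,\dP^{\nu^T}(B_{t,s})+Ce^{-\sqrt s}$. Summing over $n<T$, we get
\[
\frac1T\int_0^T\dE\big[\Psi_{F_t+a}(\nu_t)\big]\,dt\leq C\zeta_T(s).
\]
We have $w\geq\theta/6$ on $[-1,1]$. Summing over $Cs$ values of $a$ thus yields
\begin{equation}\label{eq:step1}
\frac1T\int_0^T\dE\Big[\sum_{F_t+\beta s\leq x\leq F_t+10Vs}h_x(\nu_t)\Big]dt\leq Cs^{3/2}\zeta_T(s).
\end{equation}

\smallskip\noindent
\textbf{Step 2: free evolution for a time $s$.}
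Fix $t$ and condition on $\cX_{\lceil t\rceil}$. Let $\nu^\sharp$ be obtained from $\nu_t$ by redrawing independently from $\pi_T$ all letters to the right of $F_t+10Vs$. By~\eqref{eq:cone}, the environments started from $\nu_t$ and $\nu^\sharp$ agree to the left of $F_t+9Vs$ for a time $s$, except with probability $2e^{-s}$. We apply Proposition~\ref{prop:transport} to $\nu^\sharp$, with $y=F_t+2\beta s$ and speed $u_0$, over a time $s$, and examine its three terms.

The initial term $\Phi_y(\nu^\sharp)$ is at most the sum in~\eqref{eq:step1} plus $Ce^{-c\sqrt s}$.

The final point $y+u_0s=F_t+(u-2\beta)s$ lies to the left of $J_{t,s}$. By~\eqref{eq:chain}, the final term is at least $\frac12H(\nu^\sharp e^{sL}|_{J_{t,s}}\,|\,\mu_T|_{J_{t,s}})$.

For $s'\leq s$, the point $y+u_0s'$ is within $2Vs$ of $F_t$. Blocks that start within $Vs$ of it lie to the left of $F_t+9Vs$, and by~\eqref{eq:front} they start within $20Vs$ of $F_{t+s'}$. Hence
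\[
\dE\big[I_{y+u_0s'}(\nu^\sharp e^{s'L})\big]\leq C\,\dP^{\nu^T}(B_{t+s',s})+Ce^{-\sqrt s}.
\]
Integrating over $s'\leq s$ and averaging over $t\leq T$ gives at most $Cs\,(\iota_T(s)+s/T+e^{-\sqrt s})$. With~\eqref{eq:hel} and~\eqref{eq:step1}, we conclude that
\begin{equation}\label{eq:step2}
\Delta_T(s)\leq Cs^2\zeta_T(s).
\end{equation}

\smallskip\noindent
\textbf{Step 3: induction from large scales to small ones.}
By~\eqref{eq:front}, for large $s$ the event $B_{t+s^2,s}$ implies that $J_{t,s^2}$ contains an irregular block of length $\ell_s$ at time $t+s^2$. Under $\mu_T$, a given window of that length contains one with probability at most $Cs^2e^{-c\ell_s}$. The last inequality in~\eqref{eq:hel} gives
\[
\iota_T(s)\leq s^2/T+2\Delta_T(s^2)+Cs^2e^{-c\ell_s}.
\]
Together with~\eqref{eq:step2}, this shows that for all $s$ larger than a constant,
\begin{equation}\label{eq:rec}
\iota_T(s)\leq s^5\Big(\iota_T(s^2)+e^{-cs^{1/10}}+\frac{\log T}T\Big).
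\end{equation}
On the other hand, \eqref{eq:adm}, the invariance of $\mu_T$ and a union bound over the position of the block give $\iota_T(s)\leq CT^{10}(T+s)e^{-c\ell_s}$. For large $T$, this is at most $1/T$ whenever $s\geq(\log T)^{11}$.

Fix $s$, put $s_i=s^{2^i}$, and let $k$ be the first index with $s_k\geq(\log T)^{11}$. For large $T$ we have $s_k\leq(\log T)^{22}$. Since $\prod_{j\leq i}s_j^5\leq s_i^{10}$, iterating~\eqref{eq:rec} gives
\[
\iota_T(s)\leq\sum_{i<k}s_i^{10}\Big(e^{-cs_i^{1/10}}+\frac{\log T}T\Big)+\frac{s_k^{10}}T .
\]
Hence $\limsup_T\iota_T(s)\leq e^{-cs^{1/10}}$ for large $s$, and~\eqref{eq:step2} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:one}}\label{sec:speed}

Both assertions of the theorem will follow from the next statement, in which the number of conservation laws is arbitrary.

\begin{proposition}\label{prop:speed}
Let $u\in(\gamma_+,R)$ and $\delta>0$. Suppose that $\dE^{\nu^T}[X_T]\geq(u+\delta)T$ along an admissible sequence. Then there is $v\geq u$ such that $X_n/n\to v$, $\dP$-a.s.
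\end{proposition}

We construct $v$ in Section~\ref{sec:cand}, and prove the convergence in Section~\ref{sec:dev}.

\subsection{Speed candidate}\label{sec:cand}
Call $n$ a \emph{record time} if $X_n=F_n$. The quantity $F_n-un$ increases only at record times, and by at most $2V$. As $F_T\geq X_T$, the expected number of record times in $[1,T]$ under $\dP^{\nu^T}$ is at least $\delta T/(2V)$.

Choose $n$ uniformly in $[1,T]$, and for $k\in\dZ$ set
\[
\xi_k=X_{n+k+1}-X_{n+k},\qquad r_k=\1\{n+k\text{ is a record time}\},
\]
with any convention when $n+k<0$. After extracting a subsequence, the law of $(\xi_k,r_k)_{k\in\dZ}$ converges to a shift-invariant law $\dQ$, and $\dQ(r_0=1)>0$.

Let $W_s=\frac1s\sum_{k=-s}^{-1}\xi_k$ be the past slope at scale $s$. On $\{r_0=1\}$ we have $W_s\geq u$ for every $s$, both before and after taking the limit. By Birkhoff's theorem, $W_s$ converges $\dQ$-a.s. We take for $v$ any point in the support of the law of its limit under $\dQ(\cdot\mid r_0=1)$. Then $v\geq u$ and, for every $\eps>0$,
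\begin{equation}\label{eq:cand}
\liminf_{s\to\infty}\dQ\big(r_0=1,\ |W_s-v|\leq\eps\big)>0 .
\end{equation}

Fix $\eps\in(0,1)$ and $K=\lceil5V/\beta\rceil$. For an integer $m\geq1$, put $s=Km$. The event that the trajectory \emph{bends} at scale $m$ is
\[
\cB_m=\Big\{\Big|\sum_{k=0}^{i-1}\xi_k-iW_s\Big|\geq\eps m\ \text{ for }i=s\text{ or for }i=s+m\Big\}.
\]

\begin{lemma}\label{lem:bend}
Let $q>1$ and $m_j=\lceil q^j\rceil$. Then $\sum_j\dQ(\cB_{m_j})<\infty$.
\end{lemma}

\begin{proof}
Each of the two expressions in $\cB_m$ has the form $\sum_ka_k\xi_k$, where $(a_k)$ is bounded by $2$, is supported in $[-s,2s]$, has three jumps and sums to zero. Its Fourier transform therefore satisfies $|\hat a(\omega)|\leq C\min(m^2|\omega|,|\omega|^{-1})$. Let $\varsigma$ be the spectral measure of the bounded stationary sequence $\xi$, which is finite. By Chebyshev's inequality,
\[
\dQ(\cB_m)\leq C\eps^{-2}\int\min\big((m\omega)^2,(m\omega)^{-2}\big)\,\varsigma(d\omega).
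\]
The sum of the integrands over $m=m_j$ is bounded uniformly in $\omega$.
\end{proof}

\subsection{Deviation lemma and conclusion}\label{sec:dev}

\begin{lemma}[Deviation lemma]\label{lem:dev}
For all $m$ large enough,
\[
\dP\big(|X_m-vm|\geq4\eps m\big)\leq C\,\dQ(\cB_m)+Ce^{-cm^{1/10}} .
\]
\end{lemma}

Let us first see how this gives the results.

\begin{proof}[Proof of Proposition~\ref{prop:speed}]
By Lemmas~\ref{lem:bend} and~\ref{lem:dev} and the Borel--Cantelli lemma, a.s.\ $|X_{m_j}/m_j-v|<4\eps$ for all large $j$. Since the steps are bounded, $\limsup_n|X_n/n-v|\leq4\eps+2R(q-1)$ a.s. Now let $q\downarrow1$ and $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $u\in(\gamma_+,R)$ and $\delta>0$. Let $A_T$ be the set of initial configurations from which the mean of $X_T$ is at least $(u+\delta)T$. If $\mu(A_T)\geq T^{-10}$ for infinitely many $T$, then the laws $\mu(\cdot\mid A_T)$ form an admissible sequence. By Proposition~\ref{prop:speed}, $X_n/n$ then converges a.s.\ to a constant $v>\gamma_+$.

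Suppose instead that $\mu(A_T)<T^{-10}$ for all large $T$. With probability at least $1-CT^{-7}$, none of the configurations $\tau_x\eta_{iT}$ with $0\leq i<T$ and $|x|\leq RT^2$ belongs to $A_T$. On this event, each of the $T$ increments $X_{(i+1)T}-X_{iT}$ has conditional mean at most $(u+\delta)T$, given the walk and the environment up to time $iT$. By Azuma's inequality, the sum of the centred increments exceeds $T^{7/4}$ with probability at most $e^{-c\sqrt T}$. The Borel--Cantelli lemma and the boundedness of the steps give $\limsup_nX_n/n\leq u+\delta$ a.s.

As $u$ and $\delta$ are arbitrary, either $X_n/n$ converges a.s.\ to a constant larger than $\gamma_+$, or $\limsup_nX_n/n\leq\gamma_+$ a.s. (The latter is trivial if $\gamma_+\geq R$.) Reflecting space preserves our assumptions and replaces $\gamma_\pm$ by $-\gamma_\mp$, so the symmetric statement holds as well. If $\gamma_-=\gamma_+$, the strong law follows.

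Finally, suppose that $v(\pi)=\gamma$, that $\pi_k\to\pi$, and that $v(\pi_k)\geq\gamma+3\delta$ along a subsequence. By bounded convergence there are times $T_k\uparrow\infty$ such that $X_{T_k}$ has mean at least $(\gamma+2\delta)T_k$ when $\eta_0\sim\pi_k^{\otimes\dZ}$. These laws form an admissible sequence. Proposition~\ref{prop:speed} with $u=\gamma+\delta$ gives $v(\pi)\geq\gamma+\delta$, a contradiction. The case $v(\pi_k)\leq\gamma-3\delta$ is symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dev}]
We bound the probability of $\{X_m\leq(v-4\eps)m\}$. The other deviation is treated in the same way, with the second inequality of Lemma~\ref{lem:mono} and the signs of all multiples of $\eps m$ reversed.

We work under $\dP^{\nu^T}$. Fix $n\geq s=Km$. Write $W$ and $\cB^{(n)}$ for the slope $W_s$ and the event $\cB_m$ computed from the steps around time $n$. Condition on $\cX_n$, and suppose that the event
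\[
G^{(n)}=\{n\text{ is a record time and }|W-v|\leq\eps\}
\]
occurs. Then $X_n=F_n$ and $u\leq W\leq R$. For $\eps m\geq\mathsf g$, we can choose an $\cX_n$-measurable site $z$, in the class of $X_{n+s}$ modulo $\mathsf g$, such that
\[
X_n+Ws+\eps m\leq z\leq X_n+Ws+2\eps m .
\]
Let $y=X_n+W(s+m)-\eps m$. The events $\{X_{n+s}>z\}$ and $\{X_{n+s+m}\leq y\}$ both imply $\cB^{(n)}$. Consider a second walk started from $z$ at time $n+s$, and its probability of being slow,
\[
f=P^\eta_{z,n+s}\big(X_{n+s+m}-z\leq(v-4\eps)m\big).
\]
A slow walk ends at or to the left of $y$, because $v\leq W+\eps$. By Lemma~\ref{lem:mono},
\[
f\leq\1\{X_{n+s}>z\}+\kappa^{-1}P^\eta_{X_{n+s},\,n+s}(X_{n+s+m}\leq y).
\]
Taking conditional expectations, we get
\begin{equation}\label{eq:threat}
\dE^{\nu^T}[f\mid\cX_n]\leq2\kappa^{-1}\,\dP^{\nu^T}(\cB^{(n)}\mid\cX_n).
\end{equation}

We now compare the left-hand side with its equilibrium value. Let $t\in(n-1,n]$. The variable $f$ depends on the letters within distance $Rm$ of $z$, at times in $[t+s,t+s+m]$. Hence $\dE^{\nu^T}[f\mid\cX_n]=(\nu_te^{sL})[\tilde f]$, where $\tilde f$ is the mean of $f$ as a function of $\eta_{t+s}$. By invariance of $\mu_T$ in space and time,
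\[
\mu_T[\tilde f]=\dP^{\mu_T}\big(X_m\leq(v-4\eps)m\big).
\]
By~\eqref{eq:cone}, $\tilde f$ is uniformly within $2e^{-m}$ of a $[0,1]$-valued function of the letters at distance at most $2Vm$ from $z$. These sites lie in
\[
[F_t+us-5Vm,\ F_t+Vs+5Vm]\subseteq J_{t,s},
\]
by the choice of $K$. So~\eqref{eq:hel} and~\eqref{eq:threat} show that, on $G^{(n)}$,
\[
\dP^{\mu_T}\big(X_m\leq(v-4\eps)m\big)\leq2\kappa^{-1}\,\dP^{\nu^T}(\cB^{(n)}\mid\cX_n)+\Hel\big(\nu_te^{sL}|_{J_{t,s}},\mu_T|_{J_{t,s}}\big)+4e^{-m}.
\]
Multiply by $\1_{G^{(n)}}$, take expectations, average over $t\in(s,T]$, and let $T\to\infty$. The probability on the left converges to its value under $\dP$, by finite propagation and because $\pi_T\to\pi$. The events $G^{(n)}$ and $\cB^{(n)}$ involve finitely many coordinates of $(\xi,r)$, so their averaged probabilities converge to those under $\dQ$. With Proposition~\ref{prop:fresh} and the Cauchy--Schwarz inequality, we obtain
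\[
\dQ\big(r_0=1,\ |W_s-v|\leq\eps\big)\;\dP\big(X_m\leq(v-4\eps)m\big)\leq2\kappa^{-1}\dQ(\cB_m)+Ce^{-cm^{1/10}} .
\]
The first factor is bounded below for large $m$, by~\eqref{eq:cand}.
\end{proof}

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}

In this section we only assume \ref{P1}. A line is identified with its transverse coordinate $a\in\dZ^{d-1}$. We write $a\sim a'$ for neighbours, $\Delta f(a)=\sum_{a'\sim a}(f(a')-f(a))$, and
\[
\Lambda=1+\tfrac12\log(1/\pi_*).
\]

\subsection{A Hardy-type inequality for conditional entropies}

\begin{lemma}\label{lem:lip}
For all probabilities $q,q'$ on $S$, we have $\sqrt{H(q|\pi)}\leq\sqrt{H(q'|\pi)}+\sqrt{2\Lambda}\,\Hel(q,q')$.
\end{lemma}

\begin{proof}
Let $f(y)=y\log y-y+1$ and $\chi(\zeta)=\sqrt{f(\zeta^2)}$, so that $\sqrt{H(q|\pi)}=\|\chi(\sqrt{q/\pi})\|$. It suffices to show that $\chi$ is $\sqrt{2\Lambda}$-Lipschitz on $[0,\pi_*^{-1/2}]$. With $y=\zeta^2\neq1$,
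\[
\chi'(\zeta)^2=\frac{y\log^2y}{f(y)}\leq2+\max(\log y,0)\leq2\Lambda .
\]
Indeed, for $t\geq0$, the first inequality reads $t^2\leq2(e^t-1-t)$ when $y=e^{-t}$, and it reads $t-2+(2+t)e^{-t}\geq0$ when $y=e^t$.
\end{proof}

Let $\nu=\psi\mu$, where $\psi>0$ depends on a finite box. Let $\phi:\dZ^{d-1}\to(0,\infty)$ tend to infinity. Order the lines by increasing $\phi$, breaking ties arbitrarily. Let $h_a$ be the conditional relative entropy of line $a$ given the earlier lines, so that $\sum_ah_a=H(\nu|\mu)$. For a set $U$ of lines, let $\psi_U$ be the density of the marginal on $U$. With $U_r=\{\phi\leq r\}$, define
\begin{equation}\label{eq:Phi}
\Phi(\phi,\nu)=\sum_a\phi(a)h_a=\int_0^\infty\nu\big[\log(\psi/\psi_{U_r})\big]\,dr .
\end{equation}
The integrand equals $H(\nu|\mu)-H(\nu|_{U_r}\,|\,\mu|_{U_r})$, which decreases when $U_r$ grows. So $\Phi$ does not depend on the tie-breaking, and it is continuous and non-decreasing in $\phi$.

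\begin{lemma}\label{lem:hardy}
Suppose that $|\phi(a')/\phi(a)-1|\leq\epsilon<1/(2\Lambda)$ whenever $a\sim a'$. Let $\nu_t$ follow the dynamics in the box. Then
\[
\frac d{dt}\Phi(\phi,\nu_t)\leq\lp\sum_ah_a\Big(-\Delta\phi(a)+\frac{4\Lambda}{1-2\Lambda\epsilon}\sum_{a'\sim a}\frac{(\phi(a)-\phi(a'))^2}{\phi(a')}\Big).
\]
\end{lemma}

\begin{proof}
The derivative of $\nu[\log(\psi/\psi_U)]$ is the $\nu$-mean of the full generator applied to $\log(\psi/\psi_U)$. We treat the parts of the generator separately.

A move inside $U$ contributes at most $0$. Indeed $k=\psi/\psi_U$ is the conditional density of the letters outside $U$ given those in $U$. If $k'$ is its value after the move, the conditional $\nu$-mean of $\log(k'/k)$ is minus a relative entropy. The generator $L^a$ of a line outside $U$ contributes $\nu[L^a\log\psi]\leq\mu[L^a\psi]=0$. It remains to study the exchanges that are not inside $U$, whose common rate $\lp$ we factor out.

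Let $a\sim a'$, with $a$ earlier than $a'$. Let $\nu^x=\psi^x\mu$ be the image of $\nu$ under the exchange of $(x,a)$ and $(x,a')$. Put
\[
D_x=H(\nu\,|\,\nu^x)=H(\nu^x\,|\,\nu),\qquad D=\sum_xD_x,\qquad \Theta=2\sqrt{\Lambda Dh_{a'}}+\Lambda D .
\]
Since $(y-y')\log(y/y')\geq4(\sqrt y-\sqrt{y'})^2$, we have $\Hel^2(\nu,\nu^x)\leq D_x/2$.

For each $x$, let $E_x$ be a set of sites in the lines earlier than $a'$, not containing $(x,a)$. Let $q_x$ and $q_x'$ be the conditional laws under $\nu$ of the letters at $(x,a)$ and $(x,a')$, given those in $E_x$. Under $\nu^x$, the letters in $E_x$ have the same law as under $\nu$, and the conditional law of the letter at $(x,a)$ is $q'_x$. By data processing,
\[
\nu[\Hel^2(q_x,q_x')]\leq D_x/2,\qquad \nu[H(q'_x|q_x)]\leq D_x .
\]
By convexity and the chain rule, $\sum_x\nu[H(q'_x|\pi)]\leq h_{a'}$. Lemma~\ref{lem:lip} and Minkowski's inequality now give
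\begin{equation}\label{eq:Theta}
\sum_x\nu[H(q_x|\pi)]-\sum_x\nu[H(q'_x|\pi)]\leq\Theta .
\end{equation}

We use this twice. First let $E_x$ consist of the lines earlier than $a$ and the sites $(x',a)$ with $x'<x$. The first sum in~\eqref{eq:Theta} is then $h_a$, so
\begin{equation}\label{eq:hh}
h_a-h_{a'}\leq\Theta .
\end{equation}
Next let $\phi(a)\leq r<\phi(a')$, and let $E_x$ consist of all sites of $U_r$ except $(x,a)$. At level $r$, the exchange at $x$ contributes
\[
-D_x+\nu\Big[\sum_{\sigma\in S}(q_x-q'_x)(\sigma)\log\frac{q_x(\sigma)}{\pi(\sigma)}\Big]
=-D_x+\nu\big[H(q_x|\pi)-H(q'_x|\pi)+H(q'_x|q_x)\big].
\]
By~\eqref{eq:Theta}, the sum of these contributions is at most $\Theta$. At levels $r<\phi(a)$ they sum to $-D$, and at levels $r\geq\phi(a')$ they are non-positive.

Write $\nabla=\phi(a')-\phi(a)\geq0$. Integrating over $r$, using~\eqref{eq:hh} and maximising over $D$, we bound the contribution of the pair $\{a,a'\}$ by
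\[
-\phi(a)D+\nabla\,\Theta\ \leq\ -\phi(a)D+2\nabla\,\Theta-\nabla\,(h_a-h_{a'})\ \leq\ \frac{4\Lambda\nabla^2h_{a'}}{\phi(a)-2\Lambda\nabla}-\nabla\,(h_a-h_{a'}).
\]
The sum of $\nabla\,(h_a-h_{a'})$ over all pairs is $\sum_ah_a\Delta\phi(a)$, and the lemma follows.
\end{proof}

\subsection{The information stays bounded}
Set $\beta=1+8\Lambda$ and $\alpha=1/(8\Lambda)$. Our assumption on the dimension is exactly $d-1\geq2\beta+3$. Let $X_k^\perp\in\dZ^{d-1}$ be the line of $X_k$. For a large constant $A$, define
\[
\varrho_k(a,t)=A+\lp(t-k)+|a-X_k^\perp|^2,\qquad G=\sum_{0\leq k\leq t}\varrho_k^{-\beta},\qquad \phi_t(a)=G(a,t)^{-\alpha}.
\]

\begin{lemma}\label{lem:weight}
If $A$ is large enough, then for every trajectory $X$ the weight $\phi_t$ satisfies the hypothesis of Lemma~\ref{lem:hardy} with some $\epsilon=\epsilon(A)$, and at non-integer times
\[
\partial_t\phi_t(a)-\lp\Delta\phi_t(a)+\frac{4\Lambda\lp}{1-2\Lambda\epsilon}\sum_{a'\sim a}\frac{(\phi_t(a)-\phi_t(a'))^2}{\phi_t(a')}\leq-c .
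\]
\end{lemma}

\begin{proof}
Below, $o(1)$ refers to $A\to\infty$ and is uniform in $a$, $t$ and $X$. For $a'\sim a$ we have $\varrho_k(a',t)/\varrho_k(a,t)=1+o(1)$. So $\delta_{a'}:=G(a',t)/G(a,t)-1$ is $o(1)$, and we can take $\epsilon=o(1)$. Expanding $(1+\delta_{a'})^{-\alpha}$ to second order, the left-hand side equals
\[
-\alpha G^{-\alpha-1}(\partial_t-\lp\Delta)G+\lp G^{-\alpha}\sum_{a'\sim a}\Big(4\Lambda\alpha^2-\frac{\alpha(\alpha+1)}2+o(1)\Big)\delta_{a'}^2 .
\]
As $4\Lambda\alpha^2=\alpha/2$, the last sum is non-positive for large $A$. Taylor's formula and $|a-X_k^\perp|^2\leq\varrho_k$ give
\[
(\partial_t-\lp\Delta)\varrho_k^{-\beta}\geq\lp\beta\,\varrho_k^{-\beta-1}\big(2(d-1)-1-4(\beta+1)-o(1)\big)\geq\lp\varrho_k^{-\beta-1}.
\]
It remains to show that $G_1:=\sum_{k\leq t}\varrho_k^{-\beta-1}$ is at least $cG^{1+\alpha}$. For $M\geq1$, split the sum defining $G$ according to whether $\varrho_k\leq M$. Since $\varrho_k\geq\lp(t-k)$, we get $G\leq MG_1+CM^{1-\beta}$. For large $A$ we have $G_1\leq1$, and the choice $M=G_1^{-1/\beta}$ gives $G\leq CG_1^{(\beta-1)/\beta}$. Finally, $\beta/(\beta-1)=1+\alpha$.
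\end{proof}

\begin{proposition}\label{prop:bounded}
Let $\bar\mu_T$ be the average over $k\in[1,T]$ of the laws of $\tau_{X_k}\eta_k$ under $\dP$. Then $\sup_TH(\bar\mu_T\,|\,\mu)<\infty$.
\end{proposition}

\begin{proof}
By lower semicontinuity, it suffices to prove the bound for the dynamics in a large box, uniformly in the box. As in Section~\ref{sec:fresh}, let $\nu_t$ be the law of $\eta_t$ given $X_0,\dots,X_{\lceil t\rceil}$. By ellipticity it has a positive density. We follow $\Phi(\phi_t,\nu_t)$, which starts from $0$.

Between two integer times, the weights of the finitely many lines that meet the box are analytic in $t$, up to the endpoints. So their order changes finitely many times. Lemmas~\ref{lem:hardy} and~\ref{lem:weight} give, at all other times,
\[
\frac d{dt}\Phi(\phi_t,\nu_t)\leq-c\sum_ah_a=-c\,H(\nu_t\,|\,\mu).
\]
At an integer time $k$, the term $\varrho_k^{-\beta}$ is added to $G$, which decreases $\phi$ and hence $\Phi$. After this, all lines read by the next step have weight at most $r_0:=(A+dR^2)^{\alpha\beta}$. We then condition on $X_{k+1}$.

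For $r\geq r_0$, this conditioning does not change the law of the letters outside $U_r$ given those in $U_r$. So the integrand in~\eqref{eq:Phi} is unchanged on average. For $r<r_0$, we use two facts. On average, $H(\nu|\mu)$ increases by the mutual information between the step and the environment, which is at most $\log|\cZ|$. The entropy of the marginal on $U_r$ does not decrease on average, by convexity. Altogether, each step increases the mean of $\Phi$ by at most $r_0\log|\cZ|$.

Since $\Phi\geq0$, we obtain $\int_0^T\dE[H(\nu_t|\mu)]\,dt\leq CT$. Relative entropy decreases on each interval $(k-1,k]$, so $\sum_{k=1}^T\dE[H(\nu_k|\mu)]\leq CT$. The law of $\tau_{X_k}\eta_k$ is the mean of translates of $\nu_k$, and convexity concludes the proof.
\end{proof}

\subsection{Conclusion}
Let $\mathsf P$ be the time-one kernel of the environment. The chain $(\tau_{X_n}\eta_n)$ has the Feller kernel
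\[
\mathcal Kf=\sum_{z\in\cZ}p(\cdot,z)\,\mathsf P(f\circ\tau_z).
\]
Any weak limit point $\bar\mu$ of $(\bar\mu_T)$ is invariant for $\mathcal K$. By Proposition~\ref{prop:bounded} and lower semicontinuity, $H(\bar\mu|\mu)<\infty$.

We claim that if $\mathcal K\1_B=1$ $\mu$-a.e.\ on a set $B$, then $\mu(B)\in\{0,1\}$. By ellipticity, $\mathsf P(\1_B\circ\tau_z)\geq\1_B$ $\mu$-a.e.\ for each $z\in\cZ$. Both sides have the same integral, so they are equal. As $\mathsf P$ commutes with translations, $(\mathsf P\1_B)\circ\tau_z=\1_B$ $\mu$-a.e.\ for each $z\in\cZ$. Using two distinct steps, we see that $B$ is invariant under a non-zero translation, up to a null set. Since $\mu$ is a product measure, the claim follows.

By invariance of $\bar\mu$, the claim applies to $B=\{d\bar\mu/d\mu>0\}$. So $\bar\mu$ is equivalent to $\mu$. The claim then applies to every invariant set, so $\bar\mu$ is ergodic. Finally,
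\[
X_n-\sum_{k<n}\sum_{z\in\cZ}z\,p(\tau_{X_k}\eta_k,z)
\]
is a martingale with bounded increments, hence is $o(n)$ a.s. Birkhoff's theorem gives the law of large numbers for $\bar\mu$-a.e., hence $\mu$-a.e., initial configuration. This proves Theorem~\ref{thm:high}.\qed

\appendix
\section{Proof of Proposition~\ref{prop:transport}: transport of information}\label{app}

It suffices to treat the dynamics in a box, started from a positive density. Indeed, positivity can then be removed by continuity. Restricting $\nu$ to a box decreases $\Phi_y(\nu)$, and as the box grows the terms in $I$ converge, while $\Phi$ and $\Psi$ are lower semicontinuous. Since $\partial_y\Phi_y=-\Psi_y$, we only have to prove that, for fixed $y$ and for $\nu=\psi\mu$ with $\psi>0$ depending on the box,
\begin{equation}\label{eq:goal}
\frac d{dt}\Phi_y(\nu)\leq(u_0-c_1)\Psi_y(\nu)+C_1I_y(\nu).
\end{equation}
All constants below depend on $\pi$ only through a lower bound on $\pi_*$.

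Let $\psi_x=\mu[\psi\mid\cF_{<x}]$ and write $\psi_{x+1}/\psi_x=1+b_x(\eta(x))$. Here $b_x$ is a random, $\cF_{<x}$-measurable function on $S$, with $\pi[b_x]=0$ and $\|b_x\|\leq C$. Put
\[
e_x=\nu\big[\|b_x\|^2\big],\qquad k_x=\nu\big[\|b_x\|^3\big],\qquad g_x=\nu\big[\|b_{x+1}-b_x\|^2\big].
\]
By Pinsker's inequality and Taylor's formula, $ce_x\leq h_x\leq Ce_x$ and $|h_x-e_x/2|\leq Ck_x$.

A prime denotes the value of a function after the move $\eta\mapsto\eta^{z,\sigma}$. We abbreviate
\[
\cM_z[f]=\sum_{\sigma}\mu\big[\lambda(\eta|_{[z,z+R]},\sigma)\,f\big],\qquad \cD_z=\cM_z\big[(\sqrt{\psi'}-\sqrt\psi)^2\big].
\]
Let $\omega_x=\psi_{x+2R}/\psi_x$. We view it as an $\cF_{<x}$-measurable probability density on $S^{2R}$: it is the conditional density of the word on $[x,x+2R)$.

\subsection{The entropy flux}
For a positive probability density $\omega$ on the window $[-R,R)$, let $\bar\omega$ be its marginal on $[-R,0)$, and define
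\[
\fF(\omega)=\sum_{z=-R}^{-1}\cM_z\Big[\omega\log\frac{\omega'\bar\omega}{\omega\bar\omega'}-(\omega'-\omega)+(\bar\omega'-\bar\omega)\Big].
\]

\begin{lemma}\label{lem:flux}
For every $r\in\dZ$,
\[
\frac d{dt}\sum_{x\geq r}h_x\leq-\sum_{z\geq r}\cD_z+\nu\big[\fF(\omega_{r-R})\big].
\]
\end{lemma}

\begin{proof}
We have $\sum_{x\geq r}h_x=\nu[\log(\psi/\psi_r)]$, whose derivative is $\nu[L\log(\psi/\psi_r)]$. As $\mu[L\psi]=\mu[L\psi_r]=0$, the derivative equals $\sum_zT_z$, where
\[
T_z=\cM_z\Big[\psi\log\frac{\psi'\psi_r}{\psi\psi_r'}-(\psi'-\psi)+(\psi_r'-\psi_r)\Big].
\]
If $z\geq r$, then $\psi_r'=\psi_r$. The inequality $y-1-\log y\geq(\sqrt y-1)^2$ gives $T_z\leq-\cD_z$.

Next, let $a>z+R$ and $a\geq r$. Then $T_z$ can only increase if $\psi$ is replaced by $\psi_a$. Indeed, the move and its rate are $\cF_{<a}$-measurable. So the two expressions differ by $\cM_z[\psi\log(k'/k)]$ with $k=\psi/\psi_a$, and this is an average of minus a conditional relative entropy.

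If $z<r-R$, the choice $a=r$ gives $T_z\leq0$. If $r-R\leq z<r$, take $a=r+R$ and factor out $\psi_{r-R}$, which the move leaves unchanged. The sum of these terms is $\nu[\fF(\omega_{r-R})]$.
\end{proof}

For $b:S\to\dR$ with $\pi[b]=0$, let $B(b)=\sum_{x=-R}^{R-1}b(\eta(x))$.

\begin{lemma}\label{lem:quad}
There is a quadratic form $\cQ$, with coefficients bounded by $C$, such that for every $\omega$,
\[
\fF(\omega)\leq\cQ(\omega-1)+C\|\omega-1\|^3,
\]
where $\|\cdot\|$ is the norm of $L^2(\pi^{\otimes2R})$. Moreover, $\cQ(B(b))\leq\frac12\gamma_+\|b\|^2$ for all $b\in\cC$.
\end{lemma}

\begin{proof}
The function $\fF$ is bounded above, because $\omega\leq C$, $\omega'/\bar\omega'\leq C$ and $\omega\log(\bar\omega/\omega)\leq\bar\omega$. It is smooth near $\omega=1$, where its integrand vanishes to first order. The first claim follows, with $\cQ$ the second-order term.

Let $b\in\cC$ be small and $\omega=1+B(b)$. Write $B(b)=B_-+B_+$, the sums over $[-R,0)$ and $[0,R)$, so that $\bar\omega=1+B_-$. A move increases $B_+$ by some amount $J$ and decreases $B_-$ by the same amount. The integrand is
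\[
(1+B_-+B_+)\log\frac{1+B_-}{1+B_--J}-J=B_+J+\tfrac12J^2+O(\|b\|^3).
\]
So $\cQ(B(b))=\mu[j_bB_+]+\Gamma/2$, where $\Gamma=\sum_{z=-R}^{-1}\cM_z[J^2]$.

Now let $Y=\sum_{0\leq x<N}b(\eta(x))$ with $N$ large. Only the moves across the two ends of $[0,N)$ change $Y$. Therefore
\[
0=\mu[L(Y^2)]=\big(2\mu[j_bB_+]+\Gamma\big)+\big(-2\mu[j_bB_-]+\Gamma\big).
\]
Eliminating $\Gamma$ gives $\cQ(B(b))=\frac12\mu[j_bB(b)]$, which is at most $\frac12\gamma_+\|b\|^2$ by~\eqref{eq:gamma}.
\end{proof}

\subsection{Local equilibrium}
The point of the next two lemmas is that their errors are small compared with $h_x$, however small $h_x$ is. Put $\bar g_x=\sum_{i=0}^{2R-1}g_{x+i}$.

\begin{lemma}\label{lem:oneblock}
For every $\epsilon\in(0,1)$ there is $C_\epsilon$ such that, for all $x$,
\[
\nu[\fF(\omega_x)]\leq(\gamma_++\epsilon)h_x+C_\epsilon(\cD_x+\bar g_x+k_x).
\]
\end{lemma}

\begin{proof}
We have $\omega_x=\prod_{i=0}^{2R-1}(1+b_{x+i}(\eta(x+i)))$. Replace each $b_{x+i}$ by $b_x$, one factor at a time, starting from the right. Each replacement changes the density in $L^1$ by at most $\nu[\|b_{x+i}-b_x\|\mid\cF_{<x}]$. The resulting product is $1+B(b_x)+O(\|b_x\|^2)$. All norms are equivalent on the window, so
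\begin{equation}\label{eq:E}
\omega_x=1+B(b_x)+\mathcal E_x,\qquad\|\mathcal E_x\|\leq C,\qquad\nu\big[\|\mathcal E_x\|^2\big]\leq C(\bar g_x+k_x).
\end{equation}

Let $\hat b_x$ be the orthogonal projection of $b_x$ on $\cC$. On centred functions, the quadratic form
\[
b\longmapsto\sum_{\lambda(\sigma,\sigma')>0}\Big(\sum_ib(\sigma'_i)-\sum_ib(\sigma_i)\Big)^2
\]
has kernel $\cC$. Its value at $b_x$ is therefore at least $c\|b_x-\hat b_x\|^2$. By~\eqref{eq:E}, this value is at most $C\sum(\omega_x'-\omega_x)^2+C\|\mathcal E_x\|^2$, where the sum runs over all words in the window and all moves of positive rate on $[x,x+R]$. Since $\omega_x\leq C$, and since the Hellinger distance decreases under taking marginals, the $\nu$-mean of that sum is at most $C\cD_x$. Hence
\begin{equation}\label{eq:proj}
\nu\big[\|b_x-\hat b_x\|^2\big]+\nu\big[\|\omega_x-1-B(\hat b_x)\|^2\big]\leq C(\cD_x+\bar g_x+k_x).
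\end{equation}
For any $\epsilon'\in(0,1)$, Lemma~\ref{lem:quad}, \eqref{eq:E} and Young's inequality give
\[
\fF(\omega_x)\leq\tfrac12\gamma_+\|\hat b_x\|^2+\epsilon'\|b_x\|^2+\frac C{\epsilon'}\|\omega_x-1-B(\hat b_x)\|^2+C\|b_x\|^3+C\|\mathcal E_x\|^2 .
\]
Take expectations, and use~\eqref{eq:E}, \eqref{eq:proj}, the identity $\|\hat b_x\|^2=\|b_x\|^2-\|b_x-\hat b_x\|^2$ and the comparison of $h_x$ with $e_x$.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $\bar\cD_x=\sum_{|z-x|\leq R'}\cD_z$. Then
\begin{equation}\label{eq:g}
g_x\leq e_{x+1}-e_x+C\sqrt{e_x\bar\cD_x}.
\end{equation}
Moreover, if $\ell\geq C\eps_0^{-2}$,
\begin{equation}\label{eq:large}
\nu(\|b_x\|>2\eps_0)\leq2\nu\big([x,x+\ell)\text{ is irregular}\big)+8\eps_0^{-2}\ell\sum_{z=x}^{x+\ell-1}g_z .
\end{equation}
\end{lemma}

\begin{proof}
The sequence $(b_x)$ is almost a martingale. Indeed,
\[
\nu[b_{x+1}\mid\cF_{<x}]-b_x=\frac{\nu(\eta(x+1)\in\cdot\mid\cF_{<x})-\nu(\eta(x)\in\cdot\mid\cF_{<x})}{\pi}.
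\]
The mean square norm of this difference is at most $C\Hel^2(\nu,\nu^{x,x+1})$, where $\nu^{x,x+1}$ is the image of $\nu$ under the exchange of $x$ and $x+1$. By \ref{P2}, this exchange is a bounded sequence of moves or reversed moves near $x$, each of which changes $\mu$ by a bounded factor. The Cauchy--Schwarz inequality along the sequence gives $\Hel^2(\nu,\nu^{x,x+1})\leq C\bar\cD_x$. Now~\eqref{eq:g} follows from
\[
g_x=e_{x+1}-e_x-2\nu\big[\langle b_x,\,b_{x+1}-b_x\rangle\big],
\]
where $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\pi)$.

For~\eqref{eq:large}, the empirical law of the block satisfies $\hat\pi/\pi-1=\frac1\ell\sum_{z=x}^{x+\ell-1}b_z+M$, where $M$ is an average of $\ell$ bounded martingale increments. So $\nu[\|M\|^2\mid\cF_{<x}]\leq C/\ell$, and $\|M\|\leq\eps_0/2$ with conditional probability at least $1/2$. If this happens and $\|b_x\|>2\eps_0$, then either the block is irregular, or $\|b_z-b_x\|>\eps_0/2$ for some $z$ in the block. By the Cauchy--Schwarz and Markov inequalities, the latter has probability at most $4\eps_0^{-2}\ell\sum_{z=x}^{x+\ell-1}g_z$.
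\end{proof}

\subsection{Summation}
Fix $\epsilon\in(0,1)$, to be chosen below. We have $k_x\leq2\eps_0e_x+C\nu(\|b_x\|>2\eps_0)$. Choose $\eps_0$ so small that $2\eps_0C_\epsilon e_x\leq\epsilon h_x$. Lemma~\ref{lem:oneblock} becomes, with a new constant $C_\epsilon$,
\begin{equation}\label{eq:final}
\nu[\fF(\omega_x)]\leq(\gamma_++2\epsilon)h_x+C_\epsilon\big(\cD_x+\bar g_x+\nu(\|b_x\|>2\eps_0)\big).
\end{equation}
Write $\Psi=\Psi_y(\nu)$ and $I=I_y(\nu)$, and let
\[
\mathbf D=\sum_z\phi(z-y)\cD_z,\qquad\mathbf G=\sum_xw(x-y)g_x .
\]
Recall that $w\leq\theta\phi$, and that $\log w$ and $\log\phi$ are $\theta$-Lipschitz. Summation by parts in~\eqref{eq:g} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:G}
\mathbf G\leq C\theta\Psi+C\sqrt{\theta\,\Psi\,\mathbf D}\leq C\sqrt\theta\,(\Psi+\mathbf D).
\end{equation}

Next, $\Phi_y=\sum_rw_r\sum_{x\geq r}h_x$, where $w_r=\phi(r-y)-\phi(r-1-y)$. We have $\sum_{r\leq z}w_r=\phi(z-y)$ and $w_{x+R}=(1+O(\theta))\,w(x-y)$. For small $\theta$, the length $\ell=\lceil\theta^{-1/5}\rceil$ is large enough for~\eqref{eq:large}, and $\theta\ell\leq1$, so that $w$ varies by a bounded factor on each block. Lemma~\ref{lem:flux}, \eqref{eq:final} and~\eqref{eq:large} yield
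\[
\frac d{dt}\Phi_y\leq-\mathbf D+(\gamma_++2\epsilon+C\theta)\Psi+C_\epsilon\big(\theta\mathbf D+\ell^2\mathbf G+I\big).
\]
By~\eqref{eq:G}, $\ell^2\mathbf G\leq C\theta^{1/10}(\Psi+\mathbf D)$. Hence, for all $\theta$ below some $\theta_0$ that depends on $\epsilon$,
\[
\frac d{dt}\Phi_y\leq(\gamma_++3\epsilon)\Psi+C_\epsilon I .
\]
Any $\epsilon\leq(u_0-\gamma_+)/4$ now gives~\eqref{eq:goal} with $c_1=\epsilon$. This proves Proposition~\ref{prop:transport}.\qed

\end{document}
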